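\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\title[A negatively curved minimal surface of genus five]{A negatively curved minimal surface of genus five in the four-sphere.\\ The Humbert curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Closed minimal surfaces of negative curvature in round spheres, whose existence was asked by Yau, have recently been obtained by asymptotic methods. Their genus is large and unspecified. We show that such surfaces already exist in low genus and in the lowest possible dimension: the unit sphere $S^4$ contains an embedded minimal surface of genus five whose Gauss curvature is negative at every point.

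The surface is conformal to the Humbert curve with $160$ automorphisms, and it is embedded by first eigenfunctions. The proof involves no limiting process and no computer calculation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f:(\Sigma,ds^2)\to S^n(1)$ be a closed orientable minimal surface of genus $\gamma$, with second fundamental form $\sigma$. Its Gauss curvature is $K=1-\frac12|\sigma|^2$, and for $\gamma\geq2$ the mean value of $K$ is negative. Problem 101 in Yau's list \cite{yau} asks whether $K$ can be negative everywhere. This cannot happen for $n=3$, because $\sigma$ must then vanish somewhere, Lawson \cite{lawson}. Bryant \cite{bryant} proved that $K$ is never a negative constant, whatever the value of $n$.

Examples were found only recently. Following the work of Song \cite{song} on random harmonic maps, Ancona, Labourie, Roig Sanchis and Toulisse \cite{alrt} constructed almost hyperbolic minimal surfaces in spheres of sufficiently large dimension. Caniato \cite{caniato} then reached the optimal dimension. By a perturbation argument he obtained embedded minimal surfaces in $S^4(1)$ with $K<0$ and genus $m^2+1$, for all sufficiently large $m$.

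Both results are asymptotic, and they leave open whether negative curvature is compatible with low genus. As far as we know, no specific genus has been shown to occur in any sphere. We answer this question as follows.

\begin{theorem}\label{main}
The sphere $S^4(1)$ contains a closed, orientable, embedded minimal surface of genus five with $K<0$ at every point.
\end{theorem}

The example comes from spectral geometry. The coordinates of a minimal immersion into $S^n(1)$ satisfy $\Delta f+2f=0$, and $f$ is said to be an immersion \emph{by first eigenfunctions} when $\lambda_1(ds^2)=2$. In that case $ds^2$ maximizes $\bar\lambda_1=\lambda_1\cdot\Area$ in its conformal class, Li and Yau \cite{liyau}. Karpukhin, Kusner, McGrath and Stern \cite{kkms} used equivariant versions of this extremal problem to construct minimal surfaces.

Ros \cite{ros} proved that a Riemann surface of genus $\gamma\geq3$ with $84(\gamma-1)$, $48(\gamma-1)$ or $40(\gamma-1)$ automorphisms has an equivariant minimal immersion by first eigenfunctions into some sphere. His idea is to compare the length of the orbits with the degree of an invariant divisor. When all orbits are longer, the Hopf differentials vanish and branch points cannot occur. Large automorphism groups are also used in \cite{alrt} to make harmonic maps conformal.

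We apply the counting argument of \cite{ros} in a borderline case. The Humbert curve $\HH$ has genus five and a group of $40(\gamma-1)=160$ automorphisms. Its shortest orbit has exactly as many points as a quartic differential has zeros. So the count determines the quartic Hopf differential up to a constant, and in $S^4(1)$ this turns out to be enough to control the curvature.

\begin{theorem}\label{humbert}
The Humbert curve admits a full, unbranched, conformal minimal immersion $f:\HH\to S^4(1)\subset\R^5$ with the following properties.
\begin{itemize}
\item[i)] It is equivariant under a group of $320$ signed permutation matrices, and $\Area(f)<35.84$.
\item[ii)] The induced metric has $\lambda_1=2$, with multiplicity $5$. In particular it maximizes $\bar\lambda_1$ in its conformal class.
\item[iii)] It is an embedding.
\item[iv)] Its Gauss curvature is negative everywhere.
\item[v)] Its symmetry is the largest possible: if a closed minimal surface of genus $\gamma$ in $S^4(1)$ with $K<0$ is equivariant under a group $G$ of holomorphic automorphisms, then $|G|\leq40(\gamma-1)$.
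\end{itemize}
\end{theorem}

The main point is iv). The quartic differential produces an explicit conformal metric $e^{\varphi}ds^2$, and we show that $K\leq1-e^{2\varphi}$. The Gauss--Bonnet theorem forces $e^{2\varphi}$ to be large on average, and an isoperimetric inequality for invariant sets prevents it from dropping to $1$. The level set technique goes back to Talenti \cite{talenti} and, for equations of Liouville type, to Bandle \cite{bandle} and Suzuki \cite{suzuki}. We do not decide whether genus $2$, $3$ or $4$ can occur.

\section{The Humbert curve and its automorphisms}

Let $D=\{|z|\leq1\}$, $r=|z|$ and $\omega=e^{2\pi i/5}$. For $j\in\Z_5$, let $I_j\subset\partial D$ be the closed arc from $\omega^{j-1}$ to $\omega^j$. Let $R\subset O(5)$ be the group of diagonal matrices, generated by the reflections $\tau_j:x_j\mapsto-x_j$. We glue $32$ copies of the pentagon $D$,
\[
\HH=(R\times D)/\sim,\qquad (e,z)\sim(e\tau_j,z)\quad\text{for }z\in I_j,
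\]
and we identify $D$ with $\{\mathrm{Id}\}\times D$. Four pentagons meet at each of the $40$ corners.

The function $z$ extends to $\HH$, as $z$ on the copies with $\det e=1$ and as $1/\bar z$ on the others. It is a covering of the Riemann sphere of degree $16$, simply branched at the corners. This makes $\HH$ a Riemann surface with $\chi(\HH)=32-40=-8$, so $\gamma=5$. Coverings of this kind with five arbitrary branch values are called Humbert curves; here the name always refers to $\HH$.

The involution $\tau_j$ acts antiholomorphically. Its fixed set consists of the copies of $I_j$, and it divides $\HH$ into two connected open halves. We call $\HH_j$ the half that contains $D\setminus I_j$.

The dihedral group $\mathbf D_5$ of the pentagon permutes the arcs $I_j$, and so it acts on $\R^5$ by permutation matrices. The group
\[
\widehat G=R\rtimes\mathbf D_5\subset O(5),\qquad|\widehat G|=320,
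\]
acts on $\HH$ by $e'\phi\cdot(e,z)=(e'\phi e\phi^{-1},\phi z)$. A fundamental domain is the triangle
\[
T=\{z\in D:\ 0\leq\arg z\leq\pi/5\}.
\]
Its angles in $\HH$ at the vertices $0$, $1$, $e^{i\pi/5}$ are $\pi/5$, $\pi/4$, $\pi/2$. The reflections in its sides, and their fixed spaces in $\R^5$, are as follows:
\begin{equation}\label{sides}
\begin{array}{c|c|c}
\text{side}&\text{reflection}&\text{fixed space}\\ \hline
\arg z=0&(15)(24)&x_1=x_5,\ x_2=x_4\\
\arg z=\pi/5&(25)(34)&x_2=x_5,\ x_3=x_4\\
|z|=1&\tau_1&x_1=0
\end{array}
\end{equation}
The stabilizer of a point of $T$ is generated by the reflections in the sides through that point.

The holomorphic elements of $\widehat G$ form a subgroup $G_{160}$ of order $160$ and signature $(0;2,4,5)$. Its orbits are the set of centers of the pentagons, the set of corners, the set of midpoints of the sides, and the free orbits. Their lengths are
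\begin{equation}\label{orbits}
32,\qquad40,\qquad80,\qquad160.
\end{equation}

\section{Equivariant harmonic maps into the four-sphere}

\subsection{Maps of least energy}
A map $f:\HH\to S^4(1)$ is \emph{equivariant} if $f(\phi\cdot p)=\phi f(p)$ for all $\phi\in\widehat G$. Its energy $E(f)=\frac12\int|\nabla f|^2dA$ depends only on the conformal structure.

\begin{lemma}\label{exist}
There is a real analytic equivariant harmonic map $f=(f_1,\dots,f_5):\HH\to S^4(1)$ such that $E(f)<32\cdot1.12$ and $f_j>0$ on $\HH_j$ for all $j$.
\end{lemma}

\begin{proof}
Let $T'\subset S^4(1)$ be the totally geodesic triangle with vertices in the directions
\[
v_1=(1,1,1,1,1),\qquad v_2=(0,2,3,3,2),\qquad v_3=(0,5,6,5,0).
\]
The squared lengths of these vectors are $5$, $26$, $86$. We have $\langle v_1,v_2\rangle=10$, $\langle v_1,v_3\rangle=16$ and $\langle v_2,v_3\rangle=43$, and the Gram determinant is $439$. Euler's formula for the spherical excess gives
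\[
\tan\frac{\Area(T')}2=\frac{\sqrt{439}}{\sqrt{5\cdot26\cdot86}+10\sqrt{86}+16\sqrt{26}+43\sqrt5}<\frac{21}{376}.
\]
Hence $10\Area(T')<420/376<1.12$.

Map $T$ conformally onto $T'$, sending $0$, $e^{i\pi/5}$, $1$ to the vertices given by $v_1$, $v_2$, $v_3$. Each side goes into the fixed space listed in \eqref{sides}. The map therefore extends to a continuous equivariant map in $W^{1,2}(\HH,S^4(1))$, with energy $320\Area(T')<32\cdot1.12$.

The class of equivariant $W^{1,2}$ maps is weakly closed, so it contains a map $f$ of least energy. The function $f_j$ is odd under $\tau_j$. Replacing it by $|f_j|$ on $\HH_j$ and by $-|f_j|$ on the other half preserves both equivariance and energy. So we may assume that $f_j\geq0$ on $\HH_j$.

The first variation of $E$ at $f$, in the direction of a smooth map $\xi:\HH\to\R^5$, does not change if $\xi$ is replaced by its equivariant average. Hence it vanishes, and $f$ is weakly harmonic. By H\'elein \cite{helein}, $f$ is smooth, and therefore real analytic. The functions $f_j$ are permuted transitively by $\mathbf D_5$, so none of them is zero. Since $\Delta f_j=-|\nabla f|^2f_j\leq0$ on $\HH_j$, the maximum principle gives $f_j>0$ there.
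\end{proof}

From now on $f$ denotes this map. Its coordinates belong to different characters of $R$. They are therefore linearly independent, and by analyticity they remain so on every open set.

\subsection{Conformality and branch points}
The next lemma is the counting argument of Ros \cite{ros}.

\begin{lemma}\label{minimal}
The map $f$ is an unbranched conformal minimal immersion. For the induced metric $ds^2$ we have
\begin{equation}\label{AB}
A:=\int_DdA<1.12,\qquad B:=\int_D(1-K)\,dA=A+\frac\pi2<2.7.
\end{equation}
\end{lemma}

\begin{proof}
The Hopf differential $\langle f_z,f_z\rangle dz^2$ is holomorphic and $G_{160}$-invariant. If it were nonzero it would have $16$ zeros counted with multiplicity, which \eqref{orbits} does not allow. So $f$ is a branched minimal immersion, and $\Area(f)=E(f)<35.84$.

Let $b$ be the total branching order. Since $K\leq1$, the Gauss--Bonnet theorem gives $2\pi(b-8)=\int_\HH K\,dA<35.84$. Thus $b\leq13$, and \eqref{orbits} forces $b=0$. Dividing the area and the total curvature $-16\pi$ by $32$, we obtain \eqref{AB}.
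\end{proof}

\subsection{The quartic differential}
We recall the structure equations of an oriented minimal surface in $S^4(1)$; see Tribuzy and Guadalupe \cite{tg}. Let $K^\perp$ be the normal curvature and put
\[
k_\pm=\tfrac12(1-K\pm K^\perp).
\]
The complexified normal bundle is the sum of two isotropic line bundles. The corresponding components $\sigma_\pm$ of $\sigma(\partial_z,\partial_z)dz^2$ are holomorphic. Up to constant factors, their squared norms are $k_\pm$ and their product is the quartic differential $\Omega=\langle f_{zz},f_{zz}\rangle dz^4$. Away from the zeros of $k_\pm$,
\begin{equation}\label{structure}
\Delta\log k_\pm=4K\mp2K^\perp=4-6k_\pm-2k_\mp.
\end{equation}
The sign of $K^\perp$ depends only on the orientation of $S^4(1)$. Hence a symmetry of determinant $-1$ interchanges $k_+$ and $k_-$.

We return to $f$. On $D$ minus the corners we write $ds^2=W|dz|^2$. We denote by $\Delta_0$ and $d^2z$ the Euclidean Laplacian and area element.

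\begin{lemma}\label{quartic}
For a suitable orientation of $S^4(1)$, the functions $k_+$ and $k_-/r^2$ are positive on $D$ and analytic near $D$ in $\HH$, and $k_+=k_-$ on $\partial D$. The formula
\[
e^{2\varphi}=(r+r^{-1})\sqrt{k_+k_-}
\]
defines an analytic $\widehat G$-invariant function $\varphi$ on $\HH$. There is a constant $c>0$ such that
\begin{equation}\label{model}
e^\varphi ds^2=c\,ds_0^2,\qquad ds_0^2=\frac1J\,\frac{\sqrt{1+r^2}}{|1-z^5|}\,|dz|^2,\qquad J=\int_D\frac{\sqrt{1+r^2}}{|1-z^5|}\,d^2z.
\end{equation}
\end{lemma}

\begin{proof}
Each $\tau_j$ interchanges $k_+$ and $k_-$. So these functions agree on $\partial D$, and if one of them vanished identically we would have $K\equiv1$, which is impossible. Hence $\Omega\neq0$.

The differential $\Omega$ is $G_{160}$-invariant and has $8(\gamma-1)=32$ zeros. By \eqref{orbits}, these are simple zeros at the centers of the pentagons. Thus on $D$ one of the sections $\sigma_\pm$ has no zeros, and the other has just a simple zero at the origin. This gives the assertions about $k_\pm$ and $\varphi$.

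The differential $z(1-z^5)^{-2}dz^4$ is holomorphic on $\HH$ and has the same divisor as $\Omega$, so the two are proportional. Taking norms, $W^2\sqrt{k_+k_-}$ is a constant multiple of $r|1-z^5|^{-2}$. This is \eqref{model}.
\end{proof}

By \eqref{model}, $ds_0^2$ is a smooth $\widehat G$-invariant metric on $\HH$. Its curvature is nonpositive, because $\log(1+r^2)$ is subharmonic. We denote its area measure by $m$, so that $m(D)=1$. From \eqref{model} and $\Delta_0\log W=-2KW$ we get
\begin{equation}\label{eqphi}
\Delta_0\varphi=\frac2{(1+r^2)^2}+2KW.
\end{equation}

\section{First eigenfunctions and embeddedness}

The function $f_j$ is a positive Dirichlet eigenfunction of $(\HH_j,ds^2)$ with eigenvalue $2$. So $2$ is the first Dirichlet eigenvalue of $\HH_j$, and it is simple. By even reflection, every Lipschitz function $w$ on $(D,ds^2)$ that vanishes on $I_j$ satisfies
\begin{equation}\label{rayleigh}
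\int_D|\nabla w|^2dA\geq2\int_Dw^2dA,\qquad\text{with equality only if }w\in\R f_j.
\end{equation}

The following proof adapts an argument of Choe and Soret \cite{choe}.

\begin{lemma}\label{first}
The first eigenspace of $(\HH,ds^2)$ is spanned by $f_1,\dots,f_5$.
\end{lemma}

\begin{proof}
We have $\lambda_1\leq2$. The first eigenspace is spanned by functions $u$ that are even or odd under each $\tau_j$. If $u$ is odd under some $\tau_j$, then it is a Dirichlet eigenfunction of $\HH_j$. It follows that $\lambda_1=2$ and $u\in\R f_j$.

Suppose that $u\neq0$ is $R$-invariant. By Courant's theorem, $\{u>0\}$ and $\{u<0\}$ are connected. Being $R$-invariant, they both meet the fixed set of every $\tau_j$. Their images in $\HH/R=D$ are disjoint, connected and relatively open, and each of them meets all five sides. But a path in $D$ from $I_1$ to $I_3$ meets every path from $I_2$ to $I_4$. This is a contradiction.
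\end{proof}

Embeddedness follows from a nodal argument of Rad\'o--Kneser type.

\begin{lemma}\label{nodal}
Let $u=af_i+bf_k-f_j$, where $i,j,k$ are distinct, $a,b\geq0$ and $a+b>0$. Then $D\cap\{u>0\}$ is connected, and $u$ and $du$ have no common zero in the interior of $D$.
\end{lemma}

\begin{proof}
Let $\nu$ be the outer conormal of $D$. Then $\partial_\nu f_l\leq0$ on $I_l$, and $\partial_\nu f_l=0$ on the other sides. So $\partial_\nu u\leq0$ on $\partial D\setminus I_j$.

Let $U$ be either a component of $D\cap\{u>0\}$ that misses $I_j$, or a component of $D\cap\{u<0\}$ that misses $\partial D$. Let $w$ be equal to $u$ on $U$ and to zero elsewhere. Then
\[
\int_D|\nabla w|^2dA=2\int_Dw^2dA+\int_{\partial D}w\,\partial_\nu u\leq2\int_Dw^2dA.
\]
By \eqref{rayleigh}, $u$ is a multiple of $f_j$ on $U$, which contradicts linear independence. So there is no such $U$. Since $u>0$ in the interior of $I_j$, the set $D\cap\{u>0\}$ is connected.

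Suppose that $u$ and $du$ vanish at an interior point $p$. The nodal set divides a neighborhood of $p$ into at least four sectors of alternating signs \cite{cheng}. Joining two positive sectors, we obtain a Jordan curve contained in $\{u>0\}\cup\{p\}$ and in the interior of $D$, with negative sectors on both sides. It encloses a component of $\{u<0\}$ that misses $\partial D$, and we have excluded this.
\end{proof}

\begin{lemma}\label{embedded}
The map $f$ is injective.
\end{lemma}

\begin{proof}
On $D$ we have $f_j\geq0$, with equality exactly on $I_j$. By equivariance under $R$, it is enough to show that $f$ is injective on $D$.

Suppose that $f(p)=f(q)$ for distinct points $p,q\in D$. At most two coordinates of $f(p)$ vanish, and if two do they are consecutive. After a rotation we may assume that $f_1(p)$ and $f_3(p)$ are positive. Choose $a>0$ so that $u=af_1-f_3$ vanishes at $p$ and $q$, and let $\Gamma=D\cap\{u=0\}$. Note that $u<0$ on $I_1$ and $u>0$ on $I_3$.

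Lemma \ref{nodal} applies to $u$ and to $-u/a$. So in the open disk $\Gamma$ is a regular curve with exactly two complementary components, one adjacent to $I_1$ and the other to $I_3$. Since $u$ is analytic on $\HH$, this curve is a single arc joining two distinct points of $\partial D$. At a point of $\Gamma\cap\partial D$, the function $u$ is even under the reflections $\tau_j$ that fix the point. Hence $u$ changes sign in every neighborhood of that point in $D$, and the point is an end of the arc. Thus $\Gamma$ is a closed arc whose interior lies in the open disk.

The function $f_2/f_1$ is continuous on $\Gamma$ and takes the same value at $p$ and $q$. By Rolle's theorem, its derivative along $\Gamma$ vanishes at an interior point $p'$. So there are $b,b'\in\R$ such that $v=f_2-bf_1-b'u$ and $dv$ vanish at $p'$. Now $v$ is a nontrivial combination of $f_1,f_2,f_3$, and these functions are positive at $p'$. Its coefficients therefore have both signs, and a multiple of $v$ has the form considered in Lemma \ref{nodal}. This contradicts that lemma.
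\end{proof}

\section{Isoperimetric inequalities}

Consider an open disk with a smooth metric of curvature at most $\kappa$, where $\kappa\geq0$. Bol's inequality \cite{bol,bandle} states that a smooth Jordan domain of area $a$ and boundary length $L$ satisfies
\begin{equation}\label{bol}
L^2\geq4\pi a-\kappa a^2.
\end{equation}
Suppose that $\kappa$ times the area of the whole disk is at most $2\pi$. Then the right side is increasing and subadditive in $a$. By filling in holes, \eqref{bol} extends to every relatively compact open set with smooth boundary.

We will apply this to level sets. Let $t$ be a regular value of a function $u$, let $L(t)$ be the length of $\{u=t\}$, and let $a(t)$ be the area on one side of it. The coarea formula and the Cauchy--Schwarz inequality give
\begin{equation}\label{coarea}
L(t)^2\leq|a'(t)|\,\Phi(t),\qquad\Phi(t)=\int_{\{u=t\}}|\nabla u|.
\end{equation}
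The flux $\Phi$ is conformally invariant, so we may use any conformal metric in \eqref{coarea}.

\begin{lemma}\label{iso}
Let $t$ be a regular value of $\varphi$ and let $a=m(D\cap\{\varphi<t\})$. Then the $ds_0^2$-length $L$ of $D\cap\{\varphi=t\}$ satisfies
\[
L^2\geq4\pi\min(a,1-a).
\]
\end{lemma}

\begin{proof}
By symmetry, the vertices of $T$ are critical points of $\varphi$, and the level set meets the sides of $T$ orthogonally. So $T\cap\{\varphi=t\}$ is a finite disjoint union of closed curves and arcs $\Gamma_i$, of lengths $L_i$. Each $\Gamma_i$ misses some closed side of $T$. Choose such a side, and let $U_i$ be the component of $T\setminus\Gamma_i$ that does not contain it.

Let $\pi/k$, with $k\leq5$, be the angle opposite that side. The $2k$ copies of $T$ around this vertex form a disk of nonpositive curvature. Applying \eqref{bol} with $\kappa=0$ to the union of the copies of $U_i$, we get $(2kL_i)^2\geq8\pi k\,m(U_i)$. Hence $L_i^2\geq\frac{2\pi}5m(U_i)$.

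Any two components of $T\setminus\bigcup\Gamma_i$ are separated by some $\Gamma_i$. So at most one component is not contained in $\bigcup U_i$, and this union contains either $T\cap\{\varphi<t\}$ or $T\cap\{\varphi>t\}$. Since $D$ consists of ten copies of $T$,
\[
\Big(\frac L{10}\Big)^2\geq\sum_iL_i^2\geq\frac{2\pi}5\cdot\frac{\min(a,1-a)}{10}.\qedhere
\]
\end{proof}

We also need two facts about the explicit measure $m$.

\begin{lemma}\label{measure}
\begin{itemize}
\item[(i)] If $E\subset D$ and $m(E)=a$, then
\[
\int_E\frac{d^2z}{(1+r^2)^2}\leq\min\Big(\frac{4\pi a}{3+2a},\ \frac\pi2\Big).
\]
\item[(ii)] The function $\psi=(1-r^2)/(1+r^2)$ satisfies $\int_D\psi\,dm<0.36$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $s=r^2$. By Parseval's identity for $(1-z^5)^{-1/2}$, the mean of $|1-z^5|^{-1}$ over the circle of radius $r$ is
\[
P(s)=\sum_{n\geq0}c_n^2s^{5n},\qquad c_n=4^{-n}\binom{2n}n.
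\]
Since $c_n^2\leq1/(\pi n)$ and $\sum_{n\geq3}n^{-2}<2/5$,
\[
\sum_{n\geq1}\frac{c_n^2}{5n+1}\leq\frac1{24}+\frac9{704}+\frac2{25\pi}<0.08.
\]
Therefore
\[
\frac J\pi=\int_0^1\sqrt{1+s}\,P(s)\,ds<\frac23(2\sqrt2-1)+0.08\sqrt2<\frac43.
\]

(i) The integral over all of $D$ is $\pi/2$. For the other bound, consider the measure $d\ell=(1+r^2)^{-1/2}d^2z$ on $\C$. On $D$ we have $|1-z^5|\leq1+r^2$, so $\ell(E)\leq Ja\leq4\pi a/3$. The density of $(1+r^2)^{-2}d^2z$ with respect to $\ell$ decreases with $r$. Hence the integral over $E$ is at most the integral over the centered disk of $\ell$-measure $4\pi a/3$. The radius $r_0$ of that disk satisfies $\sqrt{1+r_0^2}=1+2a/3$, and the integral over it is
\[
\pi\Big(1-\big(1+\tfrac{2a}3\big)^{-2}\Big)\leq2\pi\Big(1-\big(1+\tfrac{2a}3\big)^{-1}\Big)=\frac{4\pi a}{3+2a}.
\]

(ii) As functions of $s$, $P$ increases and $\psi$ decreases. Chebyshev's integral inequality, for the weight $\sqrt{1+s}$, gives
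\[
\int_D\psi\,dm\leq\frac{\int_0^1(1-s)(1+s)^{-1/2}ds}{\int_0^1(1+s)^{1/2}ds}=\frac{6(\sqrt2-1)}{2\sqrt2-1}-1<0.36.\qedhere
\]
\end{proof}

\section{The Gauss curvature}

We first compare $1-K$ with $e^{2\varphi}$, pointwise and in the mean. Besides $A$ and $B$ from \eqref{AB}, we use the integrals
\[
B_0=\int_De^{2\varphi}dA,\qquad\mu=\int_Dk_+\,dA,\qquad\mu_0=\int_D\frac{e^{2\varphi}}{1+r^2}\,dA.
\]
Note that $\mu\leq B<\pi$. We also put
\[
\beta(x)=(2\pi-x)\log\frac{2\pi}{2\pi-x}.
\]
On $(0,\pi)$ we have $0<\beta'<1$, so both $\beta(x)$ and $x-\beta(x)$ are increasing there.

\begin{lemma}\label{compare}
\begin{itemize}
\item[(i)] $K\leq1-e^{2\varphi}$ on $\HH$. In particular $B_0\leq B$.
\item[(ii)] $\mu_0\geq\beta(\mu)$ and $B-B_0\leq\mu-\beta(\mu)$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{quartic}, the function $\eta=\frac12\log(r^2k_+/k_-)$ is continuous on $D$, smooth in its interior and zero on $\partial D$. We have
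\begin{equation}\label{kpm}
k_+=\frac{e^{2\varphi}}{1+r^2}\,e^\eta,\qquad k_-=\frac{e^{2\varphi}}{1+r^2}\,r^2e^{-\eta}.
\end{equation}
Put $Y=k_+W$, $X=k_-W$ and $Z=X+Y=(1-K)W$. For $0<r<1$, equation \eqref{structure} gives
\[
\Delta_0\log Y=2W-4Y,\qquad\Delta_0\log X=2W-4X.
\]
It follows that
\[
\Delta_0\eta=2(X-Y),\qquad\Delta_0\log Z\geq\frac{X\Delta_0\log X+Y\Delta_0\log Y}Z\geq-4Z.
\]
The relations for $Y$, $\eta$ and $Z$ hold at the origin by continuity. So $Y|dz|^2$ and $Z|dz|^2$ are smooth metrics on the open disk, with curvature at most $2$ and area less than $\pi$. Inequality \eqref{bol} with $\kappa=2$ applies to both.

(i) Suppose that $M=\max(-\eta)>0$. Then $X/Y\leq e^{2M}$, so $X-Y\leq Z\tanh M\leq MZ$. For $0<t<M$, let $a(t)$ be the area of $\{-\eta>t\}$ in the metric $Z|dz|^2$. At regular values, the divergence theorem gives $\Phi\leq2Ma$, and \eqref{bol} gives $L^2\geq2\pi a$. By \eqref{coarea}, $-a'\geq\pi/M$ almost everywhere on $(0,M)$. Hence $B\geq\pi$, contradicting \eqref{AB}. Therefore $\eta\geq0$, and by \eqref{kpm}
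\[
1-K-e^{2\varphi}=\frac{e^{2\varphi}}{1+r^2}\,(e^\eta-1)(1-r^2e^{-\eta})\geq0.
\]

(ii) For $0<t<\max\eta$, now let $a(t)$ be the area of $\{\eta>t\}$ in the metric $Y|dz|^2$. At regular values, $\Phi\leq2a$ and $L^2\geq2a(2\pi-a)$. So $-a'\geq2\pi-a$ almost everywhere, and
\[
a(t)\leq2\pi-(2\pi-\mu)e^t.
\]
The right side vanishes at $t_0=\log\frac{2\pi}{2\pi-\mu}$. Using \eqref{kpm},
\[
\mu-\mu_0=\int_D(1-e^{-\eta})\,Y\,d^2z\leq\int_0^{t_0}e^{-t}\big(2\pi-(2\pi-\mu)e^t\big)\,dt=\mu-\beta(\mu).
\]
Finally, $e^{2\varphi}=k_+e^{-\eta}+k_-e^\eta\geq k_+e^{-\eta}+k_-$. Integrating, we get $B-B_0\leq\mu-\mu_0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{humbert}]
Item i) follows from Lemmas \ref{exist} and \ref{minimal}. Item ii) follows from Lemma \ref{first} and \cite{liyau}. Item iii) is Lemma \ref{embedded}.

To prove iv) it is enough, by Lemma \ref{compare}, to show that $\varphi>0$. Assume on the contrary that
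\[
\min\varphi=-\delta\leq0,\qquad\text{and put}\qquad\eps=0.18\,(1-e^{-2\delta}).
\]
Let $\varphi^*:[0,1]\to\R$ be the increasing rearrangement of $\varphi|_D$ with respect to $m$.

\medskip
{\bf Claim 1.} {\it We have}
\[
e^{\varphi^*(a)}\leq
\begin{cases}
1+\frac23a,&0\leq a\leq\frac12,\\[1ex]
\frac43\big(1-\frac43\eps\big)(2-2a)^{-\frac14-\eps},&\frac12<a<1.
\end{cases}
\]

Suppose first that $\varphi$ is not constant. Being analytic on $\HH$, it has finitely many critical values and its level sets have measure zero. So $\varphi^*$ is the continuous inverse of $a(t)=m(E_t)$, where $E_t=D\cap\{\varphi<t\}$, and it is $C^1$ outside a finite set.

Let $t$ be a regular value. Apply the divergence theorem on $\HH$ and divide by $32$. By \eqref{eqphi} and Lemma \ref{compare}(i), the flux of $\varphi$ through $D\cap\{\varphi=t\}$ satisfies
\[
\Phi=2\int_{E_t}\frac{d^2z}{(1+r^2)^2}+2\int_{E_t}K\,dA\leq2\int_{E_t}\frac{d^2z}{(1+r^2)^2}+2(1-e^{-2\delta})\int_{E_t}dA.
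\]
By \eqref{model}, $dA=c\,e^{-\varphi}dm$, and $c=\int_De^\varphi dA\leq\sqrt{AB_0}<2$. Hence
\[
\int_{E_t}dA\leq\min(A,\ c\,e^\delta a)\leq1.12\min(1,\ 2e^\delta a).
\]
By \eqref{coarea} and Lemma \ref{iso}, $(\varphi^*)'(a)\leq\Phi/\big(4\pi\min(a,1-a)\big)$. Using Lemma \ref{measure}(i) and $1.12/(2\pi)<0.18$, we obtain
\[
(\varphi^*)'(a)\leq
\begin{cases}
\dfrac2{3+2a}+\eps\,\dfrac{\min(1,\ 2e^\delta a)}a,&a<\frac12,\\[2ex]
\dfrac{1/4+\eps}{1-a},&a>\frac12.
\end{cases}
\]
These inequalities also hold, trivially, if $\varphi$ is constant.

Now $\varphi^*(0)=-\delta$ and $\int_0^{1/2}\min(1,2e^\delta a)\,da/a=1+\delta$. Put $\theta=e^{-\delta+\eps(1+\delta)}$. Integration gives
\[
e^{\varphi^*(a)}\leq\theta\,\big(1+\tfrac23a\big)\quad\text{for }a\leq\tfrac12,\qquad
e^{\varphi^*(a)}\leq\tfrac43\,\theta\,(2-2a)^{-\frac14-\eps}\quad\text{for }a>\tfrac12.
\]
It remains to bound $\theta$. The inequality $e^{-2\delta}\geq(1-\delta)/(1+\delta)$ gives $\eps\leq\eps(1+\delta)\leq0.36\,\delta$. So $\delta-\eps(1+\delta)\geq0.64\,\delta\geq\frac{16}9\eps$. Since $\eps<3/16$,
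\[
\theta\leq\frac1{1+\frac{16}9\eps}\leq1-\frac43\eps.
\]
This proves the claim.

\medskip
{\bf Claim 2.} {\it We have $B_0<2.02\,A$ and $\mu_0<1.7$.}

\medskip
By Claim 1, for $0<b\leq\frac12$,
\begin{equation}\label{tail}
\int_{1-b}^1e^{\varphi^*}da\leq\frac89\,(2b)^{\frac34-\eps}.
\end{equation}
Claim 1 also gives
\begin{align*}
\int_De^\varphi dm&\leq\frac7{12}+\frac89=\frac{53}{36},\\
\int_De^{-\varphi}dm&\geq\frac32\log\frac43+\frac3{10\,(1-\frac43\eps)(1+\frac45\eps)}\geq\frac32\log\frac43+\frac3{10}>0.731.
\end{align*}
Since $A=c\int_De^{-\varphi}dm$ and $B_0=c\int_De^\varphi dm$, it follows that
\[
c<\frac{1.12}{0.731}<1.533,\qquad B_0<\frac{53}{36\cdot0.731}\,A<2.02\,A.
\]

Next, $(1+r^2)^{-1}=\frac12(1+\psi)$. Here $0\leq\psi\leq1$ on $D$, and $\int_D\psi\,dm<0.36$ by Lemma \ref{measure}(ii). Among all weights with these two properties, the integral of $e^\varphi$ is largest when the weight is concentrated where $\varphi$ is largest. By \eqref{tail} and $\eps\leq0.18$,
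\[
\int_D\psi\,e^\varphi dm\leq\int_{0.64}^1e^{\varphi^*}da\leq\frac89\,(0.72)^{0.57}<\frac89\cdot0.83.
\]
Therefore
\[
\mu_0=\frac c2\int_D(1+\psi)\,e^\varphi dm<\frac{1.533}2\Big(\frac{53}{36}+\frac89\cdot0.83\Big)=0.7665\cdot2.21<1.7,
\]
and the claim is proved.

\medskip
We have $\beta(2.1)=1.7017\ldots>1.7$. By Claim 2 and Lemma \ref{compare}(ii), it follows that $\mu<2.1$, and then
\[
B-B_0\leq2.1-\beta(2.1)<0.4.
\]
Together with \eqref{AB} and Claim 2, this gives
\[
\frac\pi2=(B-B_0)+(B_0-A)<0.4+1.02\cdot1.12<1.55,
\]
which is false. Hence $\varphi>0$, and $K\leq1-e^{2\varphi}<0$ on $\HH$.

\medskip
Finally we prove v). If $|G|>40(\gamma-1)$, then $G$ has signature $(0;2,3,7)$ or $(0;2,3,8)$; see \cite{farkas}. The lengths of the orbits, divided by $\gamma-1$, are $12,28,42,84$ in the first case and $6,16,24,48$ in the second. No invariant effective divisor has degree $8(\gamma-1)$, so $\Omega\equiv0$, as observed in \cite{ros}. Then one of the functions $k_\pm$ vanishes identically, and the other is $k=1-K>1$. By \eqref{structure}, $\Delta\log k=4-6k<0$ everywhere. This is impossible on a closed surface.
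\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
The curve $\HH$ has genus five. By items iii) and iv) of Theorem \ref{humbert}, $f(\HH)$ is the required surface.
\end{proof}

\begin{remark}
By the uniqueness theorem of Montiel and Ros \cite{mr}, $ds^2$ is the only conformal metric on $\HH$ induced by a minimal immersion by first eigenfunctions. It is therefore the extremal metric that \cite{ros} attaches to this curve.
\end{remark}

\begin{remark}
The antipodal map $\tau_1\tau_2\tau_3\tau_4\tau_5$ preserves $f(\HH)$ and reverses its orientation. The quotient is an embedded nonorientable minimal surface in $\R\mathrm P^4$ with Euler characteristic $-4$ and negative curvature.
\end{remark}

We end with two questions that our method leaves open.

\smallskip
a) {\it What is the least genus of a closed orientable minimal surface in $S^4(1)$ with negative curvature?} By Theorem \ref{main} it is $2$, $3$, $4$ or $5$.

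\smallskip
b) {\it Replace the five arcs $I_j$ by $n+1$ equal arcs, with $n\geq5$. Is the equivariant map of least energy a negatively curved minimal surface in $S^n(1)$?} Our proof relies on the equations \eqref{structure}, which are special to codimension two.

\end{document}
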